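\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{note}{Note}
\numberwithin{equation}{section}

\newcommand\mf{\mathfrak}
\newcommand\mc{\mathcal}
\newcommand\g{\mathfrak g}
\newcommand\m{\mathfrak m}
\newcommand\ft{\mathfrak t}
\newcommand\fc{\mathfrak c}
\newcommand\fs{\mathfrak s}
\newcommand\OO{\mathcal O}
\newcommand\UU{\mathcal U}
\newcommand\WW{\mathcal W}
\newcommand\bG{\mathbf G}
\newcommand\dGK{d_{\mathrm{GK}}}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\pr{pr}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\PGL{PGL}

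\begin{document}
\title[Uniform expansions and fixed vectors]{Uniform asymptotic expansions and the growth of fixed vectors for $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50, 22E35}
\keywords{$p$-adic group, Gelfand--Kirillov dimension, orbital integral, Harish-Chandra character}

\begin{abstract}
Dalal, Gerbelli-Gauthier, and Marshall conjectured that the vectors fixed by the $n$th congruence subgroup in an irreducible representation $\pi$ of a reductive $p$-adic group form a space of dimension $O(q^{n(d+\epsilon)})$, uniformly in $\pi$, where $d$ is the Gelfand--Kirillov dimension of $\pi$. We prove this, with $\epsilon=0$, when the adjoint group is a product of Weil restrictions of projective general linear groups, and we disprove it for every other group. For all groups, we show that the dimension is a symplectic volume, up to a factor bounded independently of $\pi$. The proof rests on a Kim--Murnaghan-type expansion with bounded coefficients, valid on a fixed neighbourhood of the identity and in every residual characteristic.
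\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $G$ be the group of rational points of a connected, reductive group $\bG$ over a finite extension $F$ of $\mathbb Q_p$ with residue field of order $q$. Let $K_n$ be its $n$th congruence subgroup (see Remark \ref{rem:MP}). For a single irreducible, smooth representation $\pi$, the local character expansion shows that $\dim\pi^{K_n}$ grows like $q^{n\dGK(\pi)}$. Here the Gelfand--Kirillov dimension $\dGK(\pi)$ is half the largest dimension of a nilpotent orbit in that expansion.

In counting automorphic forms one needs more, since $\pi$ varies along with $n$. Bernstein's uniform admissibility theorem \cite{Ber} gives a bound independent of $\pi$, but takes no account of $\dGK(\pi)$. For general linear groups, the estimate
\begin{equation}\label{eq:conj}
\dim\pi^{K_n}\le C_\epsilon\,q^{n(\dGK(\pi)+\epsilon)}\qquad(\epsilon>0),
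\end{equation}
with $C_\epsilon$ independent of $\pi$ and $n$, was proved for supercuspidal $\pi$ by Marshall and Shin \cite[Lemma A.1]{MS}, using a theorem of Lapid \cite{Lap}. Dalal, Gerbelli-Gauthier, and Marshall extended it to all $\pi$ by means of the Zelevinsky classification \cite[Theorem 1.2.1]{DGM}. They conjectured that \eqref{eq:conj} holds for every $G$ \cite[Conjecture 1.3.1]{DGM}, and pointed to support bounds for supercuspidal matrix coefficients as a crucial input. Such bounds are the subject of the recent paper \cite{GLMS}. Our approach does not use them.

We decide the conjecture for every $G$. It holds exactly when the adjoint group of $\bG$ is a product of groups $\Res_{E/F}\PGL_m$. In that case it holds with $\epsilon=0$, and there is a matching uniform lower bound; this improves on \cite{DGM} already for $\GL_m$. In all other cases it fails for every $\epsilon<1$, even among tempered representations. See Theorem \ref{thm:main}. For anisotropic, semisimple groups the failure is easy to see, since their irreducible representations have finite but unbounded dimension. It is less evident for split groups such as $\mathrm{Sp}_4$.

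One therefore wants to know what is true in general. The weakness of the local character expansion is that its domain shrinks as the depth of $\pi$ grows. Kim and Murnaghan \cite{KM1,KM2} showed, under hypotheses that require $p$ to be large, that the domain can be enlarged if one uses orbits with a suitable semisimple part $\Gamma$ in place of nilpotent orbits. The root values of $\Gamma$ may have many different sizes. Spice \cite[\S\S7, 10]{Spice} handles this for tame, supercuspidal characters by descending to a twisted Levi subgroup one size at a time. His key observation is that the steps fit together only if the descent is also established for distributions on the Lie algebra, in particular for the orbital integrals that occur in the expansions.

We apply that idea where there is no Yu datum to supply the tower of twisted Levi subgroups. We run the whole induction on the Lie algebra, for all invariant distributions at once, and let the test function select the tower. Each step costs a bounded change of lattice. Such a loss would ruin an explicit character formula, but it is harmless for uniform estimates, and accepting it removes all conditions on $p$.

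The outcome is that every irreducible $\pi$ has an expansion
\[
\Theta_\pi(\exp X)=\sum_{\OO\in\WW(\pi)}a_\OO\,\hat\mu_\OO(X)
\]
on a neighbourhood of $0$ that is independent of $\pi$. The orbits $\OO$ have a common semisimple part, $\mu_\OO$ is Liouville measure, and the $a_\OO$ are bounded independently of $\pi$ (Theorem \ref{thm:expansion}). Moreover, $\dim\pi^{K_n}$ is uniformly comparable to the volume of the part of these orbits that lies in a ball of radius $q^n$. In particular, \eqref{eq:conj} becomes true for every $G$, with $\epsilon=0$, if the exponent is read off from this expansion instead of from the local character expansion (Theorem \ref{thm:volume}). Our constants depend on $\bG$ and $F$. They come from compactness arguments, and we do not compute them.

\subsection{Structure of the paper}

We fix notation in \S\ref{sec:notation}. The next three sections take place on the Lie algebra. A single step of descent is carried out in \S\ref{sec:descent}. We iterate it in \S\ref{sec:toral} to show that invariant distributions need only be tested on cosets that lie near a Cartan subalgebra. In \S\ref{sec:divergent}, we use this to replace test functions on the Lie algebra by finitely many test functions on a twisted Levi subalgebra.

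Representations enter in \S\ref{sec:types}, where we recall Howe's orbit method for compact groups and bound multiplicities in supercuspidal representations. The uniform expansion is proved in \S\ref{sec:characters}. We deduce the results on fixed vectors in \S\ref{sec:fixed}.

\subsection{Acknowledgements}

Several ideas are borrowed, besides those already mentioned. The nilpotent case of Proposition \ref{prop:toral} is Howe's argument \cite{Howe74}, as developed by Harish-Chandra \cite{HC99}; sharp forms of it for large $p$ are in \cite{DeB,KM1}. Recovering a twisted Levi subalgebra from small eigenvalues, as in Lemma \ref{lem:U}, follows \cite[\S4]{Spice}. Proposition \ref{prop:bounded} is due to Harish-Chandra for regular, semisimple orbits, and to Kottwitz \cite[Appendix A]{ST} for semisimple orbits, and we use their method. The formula for the formal degree in Lemma \ref{lem:cuspidal} comes from \cite{Vig,SS}. The link between genericity and Kostant slices that underlies our counterexamples appears in \cite{DR}.

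\section{Notation}\label{sec:notation}

\subsection{Reductive Lie algebras}

Let $\varpi$ be a uniformiser of $F$. Normalise the absolute value on an algebraic closure $\overline F$ by $|\varpi|=q^{-1}$, and fix a non-trivial additive character $\psi$ of $F$. Write $\g$ for the Lie algebra of $G$, and $g\cdot X$ for the adjoint action. Put $d_G=\frac12(\dim\bG-\operatorname{rk}\bG)$, where $\operatorname{rk}$ is the absolute rank.

Fix a faithful representation of $\bG$ on an $F$-vector space $V$. Its trace form $\langle\cdot,\cdot\rangle$ is non-degenerate, and we use it to identify $\g$ with its dual. Subspaces on which the form is non-degenerate carry their self-dual Haar measures.

A \emph{twisted Levi subgroup} is the centraliser of a semisimple element of $\g$. It is connected and reductive. There are finitely many conjugacy classes of Cartan subalgebras, of twisted Levi subgroups, and of nilpotent elements. It follows that the number of orbits in $\g$ with a given characteristic polynomial on $V$ is bounded. We fix a set $\mc T$ of representatives for the classes of Cartan subalgebras.

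Let $\rho(X)$ be the largest absolute value of an eigenvalue of $X$ on $V$. It also bounds the eigenvalues of $\ad X$. For a subalgebra $\mf h$ and $R>0$, put
\[
\mf h(R)=\{X\in\mf h:\rho(X)\le R\}.
\]
This set is open and closed in $\mf h$, since it is defined by bounds on the coefficients of the characteristic polynomial.

\begin{lem}\label{lem:rho}
Let $\ft$ be a Cartan subalgebra and $B\subset\g$ a bounded set. Then $\rho$ is a norm on $\ft$. There is $R_0>0$ such that, for all $R\ge R_0$, $H\in\ft$, and $Z\in B$, we have $\rho(H+Z)\le R$ if and only if $\rho(H)\le R$.
\end{lem}

\begin{proof}
Use the supremum norm on matrices in a basis of $V\otimes\overline F$ that diagonalises $\ft$, so that $\|H\|=\rho(H)$. Let $R_0$ bound the norm on $B$. If $\rho(H)\le R$, then $\rho(H+Z)\le\|H+Z\|\le R$. If $\rho(H)>R$, then $\|(H+Z)^k\|=\rho(H)^k$ for all $k$, so $\rho(H+Z)=\rho(H)$.
\end{proof}

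A \emph{lattice} is a compact, open submodule over the ring of integers of $F$. For a lattice $\Lambda$, we write $C_c(\g/\Lambda)$ for the space of compactly supported, $\Lambda$-invariant functions on $\g$. We write $[B]$ for the characteristic function of a set $B$. If $D$ is a distribution and $B$ is compact and open, then $D(B)$ means $D([B])$.

Constants implied by $\ll$ and $\asymp$ depend only on $\bG$, $F$, and our fixed choices. When a sequence indexed by $j$ is under discussion, they may depend on the sequence, but not on $j$.

\subsection{Orbital integrals}

Let $\OO=G\cdot X$ be an orbit in $\g$, and put $d(\OO)=\frac12\dim\OO$. The form $\langle X,[\cdot,\cdot]\rangle$ makes $\OO$ a symplectic manifold. The self-dual measures on its tangent spaces define the \emph{Liouville measure} $\mu_\OO$, which is a Radon measure on $\g$ \cite{Rao}. It satisfies
\begin{equation}\label{eq:hom}
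\mu_{t\OO}(tB)=|t|^{d(\OO)}\mu_\OO(B)\qquad(t\in F^\times).
\end{equation}
Nilpotent orbits are stable under multiplication by squares. By \eqref{eq:hom}, their measures are therefore linearly independent on $C_c(\g/\Lambda)$ for every lattice $\Lambda$.

The set $\g(R)$ is compact modulo conjugation, so the following result is a form of \cite[Theorem 5.11]{HC99}.

\begin{thm}[Howe, Harish-Chandra]\label{thm:HC}
For every $R>0$, there is a lattice $\Lambda$ such that every invariant distribution supported in $\g(R)$ agrees on $C_c(\g/\Lambda)$ with a linear combination of the measures of nilpotent orbits.
\end{thm}

If the conclusion holds for $(R,\Lambda)$, then it holds for $(|t|R,t\Lambda)$.

\begin{lem}\label{lem:leading}
Let $E=\sum a_\OO\mu_\OO$ be a combination of measures of nilpotent orbits that is non-negative on all cosets of some lattice. Let $B$ be a compact, open set that meets some $\OO$ with $a_\OO\ne0$, and let $d$ be the largest $d(\OO)$ for such an orbit. Then $q^{-2nd}E(\varpi^{-2n}B)$ has a positive limit as $n\to\infty$.
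\end{lem}

\begin{proof}
For every compact, open $B$, the number
\[
E(\varpi^{-2n}B)=\sum a_\OO\,q^{2nd(\OO)}\mu_\OO(B)
\]
is non-negative for large $n$. Consider only the orbits with $a_\OO\ne0$. If $\OO$ is maximal among them for the closure order, then some $B$ meets $\OO$ and none of the others, so $a_\OO>0$. For general $B$, the orbits of largest dimension among those meeting $B$ are maximal, because $B$ is open.
\end{proof}

\section{Descent to a twisted Levi subalgebra}\label{sec:descent}

In this section, $M$ is a twisted Levi subgroup with Lie algebra $\m$. We have $\g=\m\oplus\m^\perp$, and write $\pr$ for the projection to $\m$. For $Y\in\m$, put $\eta(Y)=|\det(\ad Y|_{\m^\perp})|$, and let $\m^\circ$ be the set where $\eta$ is non-zero.

We use Haar measures to regard distributions as generalised functions, which can be pulled back along submersions. The action map $G\times\m^\circ\to\g$ is a submersion. The pull-back of an invariant distribution $D$ thus has the form $1\otimes D_M$, for a unique $M$-invariant distribution $D_M$ on $\m^\circ$. This is Harish-Chandra's descent \cite{HC70}.

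At $Y\in\OO\cap\m^\circ$, the tangent space to $\OO$ is the symplectically orthogonal sum $\m^\perp\oplus[\m,Y]$. The symplectic measure on the first summand is $\eta(Y)^{-1/2}$ times our Haar measure. Therefore
\begin{equation}\label{eq:orb-descent}
(\mu_\OO)_M=\sum_{\OO'}\eta(\OO')^{-1/2}\mu_{\OO'},
\end{equation}
where $\OO'$ runs over the $M$-orbits in $\OO\cap\m^\circ$.

It is important in Lemma \ref{lem:descent} that the eigenvalues of $\ad Y$ on $\m^\perp$ need not have comparable sizes.

\begin{lem}\label{lem:descent}
Let $\Lambda$ be a lattice and $B$ a bounded set in $\g$. There is $\varepsilon>0$ with the following property. Suppose that $Z\in B$ and $Y\in\m^\circ$, and that the inverse of $\ad Y|_{\m^\perp}$ has norm at most $\varepsilon$. Then the coset $\fc=Y+Z+\Lambda$ satisfies $\pr(\fc)\subset\m^\circ$ and $G\cdot\fc=G\cdot\pr(\fc)$, and
\[
D(\fc)=\vol(\Lambda\cap\m^\perp)\,D_M(\pr(\fc))
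\]
for every invariant distribution $D$.
\end{lem}

\begin{proof}
Choose lattices $\Omega^\perp\subset\m^\perp$ and $\Omega_M\subset\m$ whose sum $\Omega$ contains $B+\Lambda$. For small $\varepsilon$ we have $Y+\Omega_M\subset\m^\circ$. Given $W\in\Omega^\perp$ and $U\in\Omega_M$, let $A\in\m^\perp$ be the solution of $[A,Y]=W$, and put
\[
\Psi(W+U)=\exp(A)\cdot(Y+U)-Y
=W+U+\sum_{k\ge1}(\ad A)^k\Bigl(\frac W{(k+1)!}+\frac U{k!}\Bigr).
\]
The last sum is a power series on $\Omega$ whose coefficients tend to $0$ with $\varepsilon$, uniformly in $Y$. For small $\varepsilon$, the map $\Psi$ is therefore a measure-preserving, analytic automorphism of $\Omega$ that stabilises every coset of $\Lambda$. In particular, $\fc=Y+\Psi(Z+\Lambda)$, which gives $G\cdot\fc=G\cdot\pr(\fc)$.

The pull-back of $D$ along $Y+\Psi$ is the generalised function $D_M(Y+U)$. To see this, pull $D$ back along $(g,W,U)\mapsto g\cdot(Y+\Psi(W+U))$, and note that this map factors through the submersion $(g,W,U)\mapsto(g\exp A,Y+U)$ to $G\times\m^\circ$. Integration over $Z+\Lambda$ now gives the formula.
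\end{proof}

\begin{prop}\label{prop:bounded}
For every compact $B\subset\g$, the numbers $\mu_\OO(B)$ are bounded as $\OO$ ranges over all orbits.
\end{prop}

\begin{proof}
We use induction on $\dim\bG$. Each orbit is a central translate of a union of boundedly many orbits of the derived group, so we may assume that $\bG$ is semisimple.

Suppose that $X$ is not nilpotent, and let $M\ne G$ be the centraliser of its semisimple part. Fix a lattice $\Lambda$. Lemma \ref{lem:descent} applies to $tX+\Lambda$ for some $t$, and \eqref{eq:orb-descent} has boundedly many terms. By induction, $\mu_\OO(tX+\Lambda)$ is bounded. By \eqref{eq:hom}, so is $\mu_\OO(X+t^{-1}\Lambda)$. This proves the result for compact sets that contain no nilpotent element. It therefore holds for every $B$ if we consider only the orbits with $\rho(\OO)>q^{-2}$.

Now take $\Lambda\supset B$ as in Theorem \ref{thm:HC} for $R=1$, and suppose that $q^{-2}<\rho(\OO)\le1$. On $C_c(\g/\Lambda)$, write $\mu_\OO=\sum b_{\OO'}\mu_{\OO'}$ with each $\OO'$ nilpotent. By linear independence and the previous paragraph, the $b_{\OO'}$ are bounded. If $b_{\OO'}\ne0$, then Lemma \ref{lem:leading} shows that $\OO'$ lies in the closure of $\bigcup_n\varpi^{2n}\OO$, so that $d(\OO')\le d(\OO)$. Hence
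\[
\mu_{\varpi^{2n}\OO}(\Lambda)=\sum b_{\OO'}\,q^{2n(d(\OO')-d(\OO))}\mu_{\OO'}(\Lambda)
\]
is bounded independently of $\OO$ and $n\ge0$. Only the finitely many nilpotent orbits remain.
\end{proof}

\section{Reduction to toral cosets}\label{sec:toral}

\begin{defn}
A compact, open set $\fc\subset\g$ \emph{reduces to} a family of compact, open sets if there are finitely many members $\fc_i\subset G\cdot\fc$ of the family, and numbers $c_i\ge0$, such that $D(\fc)=\sum c_iD(\fc_i)$ for every invariant distribution $D$.

Let $\Lambda_-\subset\Omega$ be lattices. A coset of $\Lambda_-$ is \emph{$\Omega$-toral} if it lies in $\ft+\Omega$ for some $\ft\in\mc T$. A triple of lattices $(\Lambda_-,\Lambda_+,\Omega)$ is \emph{reducing} if every coset of $\Lambda_+$ reduces to the $\Omega$-toral cosets of $\Lambda_-$.
\end{defn}

\begin{rem}\label{rem:reducing}
Reduction is transitive. A reducing triple stays reducing if we multiply it by a scalar, shrink $\Lambda_-$, or enlarge $\Lambda_+$ or $\Omega$. So, once one reducing triple exists, either $\Lambda_-$ or $\Lambda_+$ can be prescribed. In proving existence, we may replace $\mc T$ by any finite set of Cartan subalgebras, since conjugating these into $\mc T$ only requires us to shrink $\Lambda_-$ and enlarge $\Omega$.
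\end{rem}

The induction through a tower of twisted Levi subgroups takes place in Proposition \ref{prop:toral}.

\begin{prop}\label{prop:toral}
There is a reducing triple.
\end{prop}

\begin{proof}
We use induction on $\dim\bG$. A reducing triple for the derived group gives one for $G$ upon adding a lattice in the centre of $\g$. We thus assume that $\bG$ is semisimple and non-trivial.

Choose a maximal split torus $\mathbf S$ and a special vertex in its apartment. Let $K_{\mathrm{sp}}$ be the stabiliser of the vertex, and $\Lambda_+$ the Lie algebra of the associated parahoric group scheme. This lattice is $K_{\mathrm{sp}}$-stable, and is the sum of its intersections with the weight spaces of $\mathbf S$. Give $\g$ the $q^{\mathbb Z}$-valued norm with unit ball $\Lambda_+$.

We claim that every $e$ of norm $1$ has a neighbourhood $\mc V_e$ such that, if $|t|$ is large enough and $X\in t\mc V_e$, then $X+\Lambda_+$ reduces to one of the following families:
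\begin{itemize}
\item the cosets of $\Lambda_+$ whose elements have norm less than $|t|$;
\item the $\Omega_e$-toral cosets of $\Lambda_e$, for lattices $\Lambda_e\subset\Omega_e$ depending only on $e$.
\end{itemize}
Finitely many $\mc V_e$ cover the unit sphere, and cosets of bounded norm are $\Omega$-toral for large $\Omega$. The proposition therefore follows from the claim by induction on the norm.

\emph{Suppose that $e$ is nilpotent.} A Jacobson--Morozov cocharacter for $e$ defines a filtration of $\g$ with $e\in\g_{\ge2}$ and $\g_{\ge1}\subset[\g,e]$. By the Iwasawa decomposition, after conjugating $e$ by $K_{\mathrm{sp}}$, we may assume that this is the filtration defined by a cocharacter $\lambda$ of $\mathbf S$. Put $a=\lambda(\varpi)$ and $\Lambda_1=\Lambda_++a^{-1}\cdot\Lambda_+$. Then $\|a\cdot e\|<1$ and $\Lambda_1\subset\Lambda_++\g_{\ge1}$.

Choose a bounded set $B$ with $\Lambda_1\subset\Lambda_++[B,e]$. Choose $\mc V_e$ so that $[B,\mc V_e-e]\subset\Lambda_+$, and so that all elements of $a\cdot\mc V_e$ have norm less than $1$. For large $|t|$, for $X\in t\mc V_e$, and for $W\in B$, we have
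\[
\exp(W/t)\cdot(X+\Lambda_+)=X+[W,e]+\Lambda_+.
\]
Thus all cosets of $\Lambda_+$ in $X+\Lambda_1$ are conjugate, and $X+\Lambda_+$ reduces to $a\cdot(X+\Lambda_1)$. This last set is a union of cosets of $\Lambda_+$, and its elements have norm less than $|t|$ when $|t|$ is large.

\emph{Suppose that $e$ has semisimple part $s\ne0$.} Let $M\ne G$ be the centraliser of $s$, and $\mc T_M$ the analogue of $\mc T$ for $M$. Choose a lattice $\mc N\subset\m$ with $s+\mc N\subset\m^\circ$. By compactness, the inverse of $\ad Y|_{\m^\perp}$ has norm $O(|t|^{-1})$ for $Y\in t(s+\mc N)$. Next choose $r>0$ so small that $s+\m(r)\subset\m^\circ$, and that $\ft(r)\subset\mc N$ for all $\ft\in\mc T_M$. Let $\mc N'$ be a lattice in $\m$ contained in $\mc N\cap\m(r)$.

The nilpotent part of $e$ has an $M$-conjugate in $\mc N'$. Hence there is a compact $Q\subset G$ for which $\mc V_e=Q\cdot(s+\mc N')$ is a neighbourhood of $e$. Choose lattices $\Lambda^\perp\subset\m^\perp$ and $\Lambda_{M,+}\subset\m$ that lie in $g^{-1}\cdot\Lambda_+$ for all $g\in Q$. By induction, there is a reducing triple $(\Lambda_{M,-},\Lambda_{M,+},\Omega_M)$ for $M$.

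If $X\in t\mc V_e$, then $X+\Lambda_+$ is conjugate to a union of cosets
\[
\fc=Y+Z+\Lambda^\perp+\Lambda_{M,+},
\]
with $Y\in t(s+\mc N')$ and with $Z$ in a fixed bounded set. For large $|t|$, the coset $\pr(\fc)$ lies in $t(s+\mc N')$, hence in $ts+\m(|t|r)$. In $\m$, it reduces to cosets $H_i+Z_i+\Lambda_{M,-}$ with $H_i\in\ft_i\in\mc T_M$ and $Z_i\in\Omega_M$, and these also lie in $ts+\m(|t|r)$. Since $s\in\ft_i$, Lemma \ref{lem:rho} gives $\rho(H_i-ts)\le|t|r$ for large $|t|$. Thus $H_i\in t(s+\mc N)$.

For large $|t|$, Lemma \ref{lem:descent} now applies both to $\fc$ and to the cosets $\fc_i=H_i+Z_i+\Lambda^\perp+\Lambda_{M,-}$. The set $ts+\m(|t|r)$ is open, closed, and $M$-stable in $\m$, and lies in $\m^\circ$. So, for any invariant $D$, the restriction of $D_M$ to that set extends by zero to an invariant distribution on $\m$. It follows that $\fc$ reduces to the $\fc_i$, and the claim is proved.
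\end{proof}

\section{Divergent sequences}\label{sec:divergent}

We fix a reducing triple $(\Lambda,\Lambda_+,\Omega)$ with $\Lambda\subset\Lambda_+$. The lattice $\Lambda$ is arbitrary for now, and will be specified in \S\ref{sec:types}. We shall prove uniformity by passing to subsequences, which saves us from choosing a threshold between small and large root values.

\begin{defn}
Let $M$ be a twisted Levi subgroup, possibly $G$. A sequence $(\Gamma_j)$ in the centre of $\m$ is \emph{$M$-divergent} if all eigenvalues of $\ad\Gamma_j$ on $\m^\perp$ tend to infinity. We then put
\[
\eta_j=\eta(\Gamma_j)\quad\text{and}\quad\UU_j(R)=G\cdot(\Gamma_j+\m(R)).
\]
\end{defn}

The operators $\ad\Gamma_j$ are simultaneously diagonalisable, so their inverses on $\m^\perp$ tend to $0$. Thus, for any given lattice and bounded set, Lemma \ref{lem:descent} applies to $Y=\Gamma_j$ once $j$ is large.

\begin{lem}\label{lem:extract}
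Every sequence $(H_j)$ in a Cartan subalgebra $\ft$ has a subsequence that lies at bounded distance from an $M$-divergent sequence, for some $M$ with $\ft\subset\m$.
\end{lem}

\begin{proof}
Arrange that each absolute root is either bounded on $(H_j)$ or tends to infinity. The set of bounded roots is Galois stable, and contains every root in its rational span. It is therefore the root system of a twisted Levi subgroup $M$. The component of $H_j$ in $[\m,\m]$ is bounded, and we take $\Gamma_j$ to be the component in the centre.
\end{proof}

For the rest of this section, $(\Gamma_j)$ is $M$-divergent.

\begin{lem}\label{lem:U}
Fix $R>0$. The following hold for large $j$.
\begin{enumerate}
\item For $Y\in\Gamma_j+\m(R)$, we have $\eta(Y)=\eta_j$, and $\m$ is the sum of the generalised eigenspaces of $\ad Y$ for eigenvalues of absolute value at most $R$. In particular, $\m$ contains the centraliser of $Y$ in $\g$.
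\item If $g\in G$ carries an element of $\Gamma_j+\m(R)$ into $\Gamma_j+\m(R)$, then $g\in M$.
\item $\UU_j(R)$ is open and closed in $\g$.
\item For each Cartan subalgebra $\ft$, we have $\vol(\ft\cap\UU_j(R))\ll1$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $\Gamma_j$ commutes with $Y-\Gamma_j$, and the eigenvalues of $\ad(Y-\Gamma_j)$ have absolute value at most $R$.

In (2), part (1) shows that $g$ normalises $\m$. Write $g\cdot(\Gamma_j+U)=\Gamma_j+U'$. The difference $U'-g\cdot U=g\cdot\Gamma_j-\Gamma_j$ is central in $\m$, so $U'$ and $g\cdot U$ commute, and $\rho(g\cdot\Gamma_j-\Gamma_j)\le R$. Average $\Gamma_j$ over the group generated by the image of $g$ in the finite group $N_G(M)/M$. We obtain a $g$-fixed element of the centre of $\m$ at bounded distance from $\Gamma_j$. For large $j$, its centraliser is $M$.

The set $\UU_j(R)$ is open because $G\times\m^\circ\to\g$ is a submersion. Let $X=X_s+X_n$ be the Jordan decomposition of a point in its closure, and let $\mf h$ be the centraliser of $X_s$. The set $G\cdot(X_s+\mf h(R))$ is a neighbourhood of $X$. After conjugating $X$, we thus have $X_s+U=\Gamma_j+U'$ with $U\in\mf h(R)$ and $U'\in\m(R)$. Both $X_s$ and $U$ commute with this element, so they lie in $\m$ by (1). Hence $U$ commutes with $U'$, and $X_s-\Gamma_j=U'-U$ lies in $\m(R)$. By (1) again, $X_n\in\m$, so $X\in\Gamma_j+\m(R)$. This proves (3).

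If $g\cdot(\Gamma_j+U)\in\ft$ with $U\in\m(R)$, then $g^{-1}\cdot\ft\subset\m$ by (1), so $g\cdot\Gamma_j\in\ft$. The number of conjugates of $\Gamma_j$ in $\ft$ is at most the order of the absolute Weyl group. Thus boundedly many translates of $\ft(R)$ cover $\ft\cap\UU_j(R)$.
\end{proof}

\begin{lem}\label{lem:sample}
There is $R_0$, depending only on $M$ and the reducing triple, with the following property. For each $R\ge R_0$, there is a finite collection $\mc S$ of compact, open subsets of $\m(R)$, independent of the sequence $(\Gamma_j)$, such that the following holds for large $j$. If $\fc$ is an $\Omega$-toral coset of $\Lambda$ that meets $\UU_j(R)$, then there are $\fs\in\mc S$ and $c>0$ with
\[
G\cdot\fc=G\cdot(\Gamma_j+\fs)\quad\text{and}\quad D(\fc)=c\,D_M(\Gamma_j+\fs)
\]
for all invariant $D$. In particular, $\fc\subset\UU_j(R)$.
\end{lem}

\begin{proof}
For $\ft\in\mc T$, only finitely many twisted Levi subalgebras contain $\ft$, and $N_G(M)/M$ is finite. So there are finitely many cosets $Mg$ with $g\cdot\ft\subset\m$. Fix representatives $g$ for them. Let $R_0$ be as in Lemma \ref{lem:rho} for all the resulting pairs $(g\cdot\ft,\pr(g\cdot\Omega))$. Let $\mc S$ consist of the cosets of $\pr(g\cdot\Lambda)$ in $(g\cdot\ft)(R)+\pr(g\cdot\Omega)$, for all such $\ft$ and $g$. They lie in $\m(R)$.

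Suppose that the conclusion fails for cosets $\fc_j=H_j+Z_j+\Lambda$, with $Z_j\in\Omega$, along a subsequence. We may assume that the $H_j$ lie in a single $\ft\in\mc T$. By Lemma \ref{lem:extract}, we may also assume that they are at bounded distance from an $M'$-divergent sequence, where $\ft\subset\m'$. Write $\pr'$ for the projection to $\m'$.

Lemma \ref{lem:descent}, applied to $M'$, gives $Z_j'\in\pr'(\Omega)$ and $g\in G$ with
\[
g\cdot(H_j+Z_j')\in\Gamma_j+\m(R).
\]
Lemma \ref{lem:U}(1), applied to both sequences with a sufficiently large radius, gives $g\cdot\m'=\m$ for large $j$. After multiplying by an element of $M$, we may therefore take $g$ to be one of our representatives. Then $\Gamma_j\in g\cdot\ft$ and $g\cdot Z_j'\in\pr(g\cdot\Omega)$, so Lemma \ref{lem:rho} shows that $H=g\cdot H_j-\Gamma_j$ lies in the bounded set $(g\cdot\ft)(R)$. Now apply Lemma \ref{lem:descent} for $M$ to
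\[
g\cdot\fc_j=\Gamma_j+(H+g\cdot Z_j)+g\cdot\Lambda.
\]
It gives the conclusion for large $j$, with $\fs=H+\pr(g\cdot(Z_j+\Lambda))$. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:sample}
Keep the notation of Lemma \ref{lem:sample}, and fix $t\in F^\times$. If $j$ is large, then, for every non-negative $f\in C_c(\g/t\Lambda_+)$, there are $c_\fs\ge0$ such that
\[
D(f)=\sum_{\fs\in\mc S}c_\fs\,D_M(\Gamma_j+t\fs)
\]
for all invariant distributions $D$ supported in $\UU_j(|t|R)$.
\end{cor}

\begin{proof}
For $t=1$, reduce to toral cosets, discard those that miss $\UU_j(R)$, and apply Lemma \ref{lem:sample}. In general, apply this case to the sequence $(t^{-1}\Gamma_j)$. Descent commutes with dilation up to a positive constant.
\end{proof}

\section{Restriction to a small subgroup}\label{sec:types}

Choose an open, closed, $G$-stable neighbourhood $\g_0$ of $0$ on which the exponential map is an equivariant, analytic, open embedding. For a smooth representation $\pi$ of finite length, define an invariant distribution $D_\pi$ on $\g$ by
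\[
D_\pi(\hat\phi)=\tr\int_{\g_0}\phi(X)\pi(\exp X)\,dX,
\quad\text{where}\quad
\hat\phi(Y)=\int_\g\phi(X)\psi(\langle X,Y\rangle)\,dX.
\]
Thus $D_\pi$ is the inverse Fourier transform of the character near the identity.

Fix a lattice $L$, obtained by multiplying an arbitrary lattice by a sufficiently high power of $\varpi$. Then $\frac12L\subset\g_0$ and $[L,L]\subset p^2L$. The sets
\[
K=\exp L,\qquad K'=\exp(\tfrac12L),\qquad K_n=\exp(\varpi^nL)\quad(n\ge0)
\]
are pro-$p$ groups normalised by $K'$, and $\exp$ carries Haar measure on $L$ to Haar measure on $K$. We also require that $K$ stabilise each member of a fixed, finite set of representatives for the $G$-orbits of facets in the reduced building.

From now on, the first member $\Lambda$ of our reducing triple is the annihilator of $L$ under $\psi(\langle\cdot,\cdot\rangle)$. We then have
\begin{equation}\label{eq:dim}
\dim\pi^{K_n}=D_\pi(\varpi^{-n}\Lambda).
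\end{equation}

\begin{rem}\label{rem:MP}
The conjecture in \cite{DGM} is stated for the Moy--Prasad subgroups $G_{x,n}$ at a fixed point $x$. There is $c$ such that $K_{n+c}\subset G_{x,n}\subset K_{n-c}$ for all large $n$. Our estimates in terms of powers of $q$ therefore apply to those subgroups too, with different constants.
\end{rem}

We use the orbit method in the following form; see \cite[Theorem 1.1]{Howe77} and \cite[\S17]{HC99}. The group $K'$ differs from $K$ only when $p=2$.

\begin{thm}[Howe]\label{thm:Kirillov}
There is a bijection between the $K'$-orbits $\mathbf d$ of irreducible representations of $K$ and the $K'$-orbits $O$ in $\g/\Lambda$, under which
\[
\sum_{\tau\in\mathbf d}\dim(\tau)\tr\tau(\exp X)=\sum_{Y\in O}\psi(\langle X,Y\rangle)\qquad(X\in L).
\]
\end{thm}

For $Y\in\g$, let $\tau_Y$ be a member of the class that corresponds to the orbit of $Y+\Lambda$. Put $\Delta(Y)=\max_{k\ge0}\|\bigwedge^k\ad Y\|$, using supremum norms in a fixed basis.

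\begin{lem}\label{lem:types}
Let $\pi$ have finite length.
\begin{enumerate}
\item $D_\pi(Y+\Lambda)=m/\dim\tau_Y$, where $m$ is the multiplicity of $\tau_Y$ in $\pi$.
\item If $\pi$ is irreducible, and $D_\pi$ is non-zero on the cosets $\fc$ and $\fc'$ of $\Lambda$, then $\fc'$ meets $G\cdot\fc$.
\item $(\dim\tau_Y)^2\asymp\Delta(Y)$, uniformly in $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Theorem \ref{thm:Kirillov}, since $K'$-conjugate representations have the same multiplicity in $\pi$.

For (2), write $\fc=Y+\Lambda$ and $\fc'=Y'+\Lambda$. By irreducibility, there is $g$ such that $\tau_{Y'}$ and the $g$-conjugate of $\tau_Y$ have a common constituent on $K\cap gKg^{-1}=\exp(L\cap g\cdot L)$. The corresponding sums in Theorem \ref{thm:Kirillov} then have positive inner product on $L\cap g\cdot L$. Thus $k'\cdot Y'-gk\cdot Y\in\Lambda+g\cdot\Lambda$ for some $k,k'\in K'$, which gives (2).

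For (3), evaluate Theorem \ref{thm:Kirillov} at $X=0$. It shows that $(\dim\tau_Y)^2$ is comparable to the index in $K$ of the stabiliser of $Y+\Lambda$. For $W\in L$, we have
\[
\exp(W)\cdot Y-Y=\frac{e^{\ad W}-1}{\ad W}[W,Y],
\]
and the operator on the right is an automorphism of $\Lambda$. The index is therefore $[\Lambda+[L,Y]:\Lambda]$. By the theory of elementary divisors, this is comparable to $\Delta(Y)$.
\end{proof}

\begin{rem}\label{rem:dim}
Let $(\Gamma_j)$ be $M$-divergent, and let $j$ be large. The norm of an exterior power is at least its spectral radius, so $\dim\tau_Y\gg\eta_j^{1/2}$ for all $Y\in\UU_j(R)$. If $Y-\Gamma_j$ is bounded, then also $\dim\tau_Y\ll\eta_j^{1/2}$, as we see by expanding minors in a basis that diagonalises the centre of $\m$.
\end{rem}

Lemma \ref{lem:cuspidal} is the source of the bound on our coefficients. It does not require $\pi$ to be compactly induced.

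\begin{lem}\label{lem:cuspidal}
Let $\pi$ be irreducible and supercuspidal, and let $b(\pi)$ be the least dimension of an irreducible constituent of $\pi|_K$. Then $D_\pi(Y+\Lambda)\ll b(\pi)^{-1}$, uniformly in $\pi$ and $Y$.
\end{lem}

\begin{proof}
An unramified twist does not change $\pi|_K$, so we assume that $\pi$ is unitary. Let $Z_G$ be the centre of $G$, and give $KZ_G/Z_G$ volume $1$. Suppose that $\tau$ has multiplicity $m$ in $\pi|_K$, and let $e_\tau$ be the isotypic projection. By Schur orthogonality, the integral of $|\tr(e_\tau\pi(g))|^2$ over $G/Z_G$ is $m\dim(\tau)/\deg(\pi)$, where $\deg(\pi)$ is the formal degree. Its integral over $KZ_G/Z_G$ is $m^2$. Thus $m/\dim\tau\le1/\deg(\pi)$, and it suffices to show that $\deg(\pi)\gg b(\pi)$.

Schneider and Stuhler \cite[Theorem II.3.1]{SS} give a finite resolution of $\pi$ whose $i$th term is the sum, over our representative facets $\sigma$ of dimension $i$, of the representations compactly induced from $\pi^{U_\sigma}$ twisted by a sign. The induction is from the stabiliser $P_\sigma$, and $U_\sigma$ is a sufficiently small, compact, open, normal subgroup of $P_\sigma$. All the terms, and $\pi$ itself, are finitely generated and projective among representations with the central character of $\pi$. The formal dimension of such a representation is the value at $1$ of the trace of an idempotent defining it, and is additive on direct sums. Since the resolution splits, we obtain, as in \cite{Vig} and \cite[\S III.4]{SS},
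\[
\deg(\pi)=\sum_\sigma(-1)^{\dim\sigma}\frac{\dim\pi^{U_\sigma}}{[P_\sigma:KZ_G]}.
\]
Each $\pi^{U_\sigma}$ is $K$-stable. The dimensions of the irreducible representations of $K$ are powers of $p$, so every numerator is divisible by $b(\pi)$. The denominators do not depend on $\pi$, and $\deg(\pi)$ is positive. Hence $\deg(\pi)\ge b(\pi)/\prod_\sigma[P_\sigma:KZ_G]$.
\end{proof}

\section{Uniform expansions of characters}\label{sec:characters}

We keep the notation of \S\ref{sec:types}. Lemma \ref{lem:support} plays the role of an infinitesimal character, determined up to bounded error.

\begin{lem}\label{lem:support}
Let $(\pi_j)$ be a sequence of irreducible representations. After passing to a subsequence, there are $M$, an $M$-divergent sequence $(\Gamma_j)$, and $R\ge R_0$ such that the following hold.
\begin{enumerate}
\item Every coset of $\Lambda$ on which $D_{\pi_j}$ is non-zero meets $\UU_j(R)$, and is contained in it if the coset is $\Omega$-toral.
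\item $D_{\pi_j}$ and $[\UU_j(R)]D_{\pi_j}$ agree on $C_c(\g/\Lambda_+)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:dim}, $D_{\pi_j}$ does not vanish on $C_c(\g/\Lambda_+)$. It is therefore non-zero on some $\Omega$-toral coset $\fc_j$ of $\Lambda$. By Lemma \ref{lem:extract}, we may assume that $\fc_j=\Gamma_j+Z_j+\Lambda$, with $(\Gamma_j)$ $M$-divergent and $(Z_j)$ bounded. By Lemma \ref{lem:descent}, there is $R\ge R_0$ such that $\fc_j\subset\UU_j(R)$ for large $j$. Part (1) now follows from Lemmas \ref{lem:types}(2) and \ref{lem:sample}.

By Lemma \ref{lem:sample}, an $\Omega$-toral coset is either contained in $\UU_j(R)$ or disjoint from it. The two invariant distributions in (2) agree on it in either case, so they agree on $C_c(\g/\Lambda_+)$.
\end{proof}

For $f\ge0$, write $\|f\|_G$ for the supremum of $\mu_\OO(f)$ over the regular, semisimple orbits $\OO$.

\begin{prop}\label{prop:majorant}
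There is a lattice $\Lambda^\sharp\supset\Lambda$ such that $D_\pi(f)\ll\|f\|_G$, uniformly for irreducible $\pi$ and non-negative $f\in C_c(\g/\Lambda^\sharp)$.
\end{prop}

\begin{proof}
We first show that $\Lambda_+$ works for supercuspidal representations. It is enough to show that every sequence $(\pi_j)$ of them has a subsequence along which the bound holds. Take the one in Lemma \ref{lem:support}. Remark \ref{rem:dim} gives $b(\pi_j)\gg\eta_j^{1/2}$. By Lemmas \ref{lem:cuspidal} and \ref{lem:support}(1), the inequality
\[
D_{\pi_j}(f)\ll\eta_j^{-1/2}\int_{\UU_j(R)}f(X)\,dX
\]
holds when $f$ is the characteristic function of an $\Omega$-toral coset of $\Lambda$. Both sides are invariant distributions, and reduction uses non-negative coefficients. So the inequality holds for all non-negative $f\in C_c(\g/\Lambda_+)$. By the Weyl integration formula,
\[
\int_{\UU_j(R)}f(X)\,dX\ll\sum_{\ft\in\mc T}\int_{\ft\cap\UU_j(R)}|\det(\ad H|_{\g/\ft})|^{1/2}\mu_{G\cdot H}(f)\,dH.
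\]
By Lemma \ref{lem:U}(1, 4), this is $\ll\eta_j^{1/2}\|f\|_G$, as required.

A general $\pi$ is a subquotient of $\Ind_P^G\sigma$, where $P=MN$ is one of finitely many standard parabolic subgroups and $\sigma$ is an irreducible, supercuspidal representation of $M$. With $K_{\mathrm{sp}}$ a special, maximal, compact subgroup, put
\[
f^P(Y)=\int_{K_{\mathrm{sp}}}\int_{\mf n}f(k\cdot(Y+W))\,dW\,dk\qquad(Y\in\m).
\]
Up to fixed positive constants, the map $f\mapsto f^P$ commutes with Fourier transforms, and preserves the Liouville integrals at elements of $\m$ that are regular and semisimple in $\g$ \cite[\S13]{Kot05}. By continuity, $\|f^P\|_M\ll\|f\|_G$.

Near $0$, the exponential map of $P$ preserves Haar measure and commutes with projection to $M$. So van Dijk's formula for induced characters \cite{vD} gives
\[
D_{\Ind_P^G\sigma}(f)=c_P\,D_\sigma(f^P)\qquad(f\in C_c(\g/\Lambda^\sharp)),
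\]
where $c_P>0$ and the large lattice $\Lambda^\sharp$ are independent of $\sigma$. After enlarging $\Lambda^\sharp$, we may apply the supercuspidal case for $M$ to $f^P$. Finally, $D_\pi(f)\le D_{\Ind_P^G\sigma}(f)$ by Lemma \ref{lem:types}(1).
\end{proof}

\begin{thm}\label{thm:expansion}
There are $n_0\ge0$ and $C\ge1$ with the following property. For every irreducible $\pi$, there are a semisimple $\Gamma\in\g$, a non-empty set $\WW(\pi)$ of orbits with semisimple part conjugate to $\Gamma$, and numbers $a_\OO$ with $0<|a_\OO|\le C$, such that
\[
D_\pi(f)=\sum_{\OO\in\WW(\pi)}a_\OO\,\mu_\OO(f)
\]
for all $f\in C_c(\g/\varpi^{-n_0}\Lambda)$. If, in addition, $f\ge0$, then
\[
D_\pi(f)\ge C^{-1}\sum_{\OO\in\WW(\pi)}\mu_\OO(f).
\]
\end{thm}

\begin{note}
The first assertion says that $\Theta_\pi\circ\exp=\sum a_\OO\hat\mu_\OO$ on $G\cdot\varpi^{n_0}L$. We do not claim that $\Gamma$ or $\WW(\pi)$ is unique.
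\end{note}

\begin{proof}
If the theorem is false, then, for each $j$, some $\pi_j$ violates it with $n_0=C=j$. It therefore suffices to find $n_0$ and $C$ that work along a subsequence of an arbitrary sequence $(\pi_j)$. Take $M$, $\Gamma_j$, and $R$ from Lemma \ref{lem:support}, and $\mc S$ from Lemma \ref{lem:sample}. Write $D_j=D_{\pi_j}$. In this proof, $\OO'$ denotes a nilpotent orbit in $\m$, and $\OO'_j=G\cdot(\Gamma_j+\OO')$.

By \eqref{eq:orb-descent} and Lemma \ref{lem:U}(1, 2), the following holds for any fixed $R'$ and large $j$.
\begin{itemize}
\item[$(*)$] For $U\in\m(R')$, the descent of $\mu_{G\cdot(\Gamma_j+U)}$ agrees on $\Gamma_j+\m(R')$ with the translate by $\Gamma_j$ of $\eta_j^{-1/2}\mu_{M\cdot U}$.
\end{itemize}

\emph{Existence.} Restrict $\eta_j^{1/2}(D_j)_M$ to $\Gamma_j+\m(R)$, translate it to $\m(R)$, and extend it by zero. Call the result $E_j$. By Theorem \ref{thm:HC} for $M$, there are a lattice $\Lambda_M$, independent of $j$, and numbers $a_{\OO',j}$ such that $E_j=\sum a_{\OO',j}\mu_{\OO'}$ on $C_c(\m/\Lambda_M)$.

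Choose $t$ with $|t|\ge1$ so that $t\fs$ is $\Lambda_M$-invariant for every $\fs\in\mc S$. The distribution
\[
[\UU_j(R)]D_j-\sum a_{\OO',j}\,\mu_{\OO'_j}
\]
is supported in $\UU_j(R)$. For large $j$, by $(*)$ and Lemma \ref{lem:U}(2), its descent agrees on $\Gamma_j+\m(|t|R)$ with the translate of $\eta_j^{-1/2}(E_j-\sum a_{\OO',j}\mu_{\OO'})$. The descent thus vanishes on each $\Gamma_j+t\fs$. Corollary \ref{cor:sample} and Lemma \ref{lem:support}(2) give, for large $j$,
\begin{equation}\label{eq:seq}
D_j=\sum a_{\OO',j}\,\mu_{\OO'_j}\quad\text{on }C_c(\g/t\Lambda_+).
\end{equation}

\emph{Coefficients.} Choose lattices $\Lambda_1^\perp\subset\m^\perp$ and $\Lambda_{1,M}\subset\m$ whose sum $\Lambda_1$ contains $t\Lambda_++\Lambda^\sharp$. Fix $Z\in\m$. For large $j$, equation \eqref{eq:seq}, Lemma \ref{lem:descent}, and $(*)$ give
\begin{equation}\label{eq:coeff}
\eta_j^{1/2}D_j(\Gamma_j+Z+\Lambda_1)=\vol(\Lambda_1^\perp)\sum a_{\OO',j}\,\mu_{\OO'}(Z+\Lambda_{1,M}).
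\end{equation}
In the same way, Lemma \ref{lem:descent}, $(*)$, and Proposition \ref{prop:bounded} for $M$ give $\|[\Gamma_j+Z+\Lambda_1]\|_G\ll\eta_j^{-1/2}$. By Proposition \ref{prop:majorant}, the left side of \eqref{eq:coeff} is bounded.

By Lemma \ref{lem:types}(1), that side is a sum of $[\Lambda_1:\Lambda]$ terms $m\,\eta_j^{1/2}/\dim\tau_Y$, where $m$ is a non-negative integer and $Y-\Gamma_j$ is bounded. The quotient $\eta_j^{1/2}/\dim\tau_Y$ is an integer power of $p^{1/2}$, and is bounded away from $0$ by Remark \ref{rem:dim}. Hence \eqref{eq:coeff} takes only finitely many values as $j$ varies.

Finitely many $Z$ determine the $a_{\OO',j}$, by linear independence. After passing to a subsequence, we may therefore assume that $a_{\OO',j}=a_{\OO'}$ is independent of $j$. These numbers are not all $0$, by \eqref{eq:dim}. Now \eqref{eq:coeff} shows that $E=\sum a_{\OO'}\mu_{\OO'}$ is non-negative on every coset of $\Lambda_{1,M}$.

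\emph{The lower bound.} Put $E^+=\sum_{a_{\OO'}\ne0}\mu_{\OO'}$. By Lemma \ref{lem:leading}, we can choose $u=\varpi^{-2n}$ with $|u|\ge|t|$ so that, for each $\fs\in\mc S$, the numbers $E(u\fs)$ and $E^+(u\fs)$ are both positive or both $0$. Since $\mc S$ is finite, there is $c>0$ with $E(u\fs)\ge cE^+(u\fs)$ for all $\fs$. Corollary \ref{cor:sample}, $(*)$, and \eqref{eq:seq} now give
\[
D_j(f)\ge c\sum_{a_{\OO'}\ne0}\mu_{\OO'_j}(f)
\]
for large $j$ and all non-negative $f\in C_c(\g/u\Lambda_+)$. We take $\WW(\pi_j)=\{\OO'_j:a_{\OO'}\ne0\}$.
\end{proof}

\section{Growth of fixed vectors}\label{sec:fixed}

\subsection{Arbitrary groups}

Let $\pi$ be irreducible. Its \emph{level} $\ell(\pi)$ is the least $n\ge0$ with $\pi^{K_n}\ne0$. The local character expansion says that $D_\pi=\sum c_\OO(\pi)\mu_\OO$, a sum over nilpotent orbits, on the functions invariant under some lattice depending on $\pi$. By definition, $\dGK(\pi)$ is the largest $d(\OO)$ with $c_\OO(\pi)\ne0$. By \eqref{eq:dim} and Lemma \ref{lem:leading}, it is the limit of $n^{-1}\log_q\dim\pi^{K_n}$.

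Fix for each $\pi$ an expansion as in Theorem \ref{thm:expansion}, and put
\[
\delta(\pi)=\max\{d(\OO):\OO\in\WW(\pi)\}.
\]
Everything below holds for any such choice.

\begin{thm}\label{thm:volume}
Uniformly for irreducible $\pi$ and $n\ge n_0$, we have
\[
\dim\pi^{K_n}\asymp\sum_{\OO\in\WW(\pi)}\mu_\OO(\varpi^{-n}\Lambda).
\]
Consequently, $\dim\pi^{K_n}\ll q^{n\delta(\pi)}$ uniformly for all $\pi$ and $n\ge0$, and $\dGK(\pi)\le\delta(\pi)\le d_G$.
\end{thm}

\begin{proof}
The first assertion follows from \eqref{eq:dim} and Theorem \ref{thm:expansion}. The set $\WW(\pi)$ has bounded size, and
\[
\mu_\OO(\varpi^{-n}\Lambda)=q^{nd(\OO)}\mu_{\varpi^n\OO}(\Lambda)\ll q^{nd(\OO)}
\]
by Proposition \ref{prop:bounded}. For $n<n_0$, use $\pi^{K_n}\subset\pi^{K_{n_0}}$. Letting $n\to\infty$ gives $\dGK(\pi)\le\delta(\pi)$.
\end{proof}

In particular, for every $G$, the estimate \eqref{eq:conj} holds with $\epsilon=0$ for the representations with $\dGK(\pi)=d_G$.

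Taking $n=\max\{\ell(\pi),n_0\}$ shows that some orbit in $\WW(\pi)$ meets $\varpi^{-n}\Lambda$. Thus
\begin{equation}\label{eq:level}
\rho(\Gamma)\ll q^{\ell(\pi)}.
\end{equation}

\begin{cor}\label{cor:coeff}
Uniformly for irreducible $\pi$, nilpotent $\OO$, and $n\ge\ell=\ell(\pi)$, we have
\[
|c_\OO(\pi)|\ll q^{\ell(\delta(\pi)-d(\OO))}
\quad\text{and}\quad
\dim\pi^{K_n}\ll q^{\ell\delta(\pi)+(n-\ell)\dGK(\pi)}.
\]
\end{cor}

\begin{proof}
By \eqref{eq:level} and Theorems \ref{thm:expansion} and \ref{thm:HC}, there is an even integer $k=\ell+O(1)$, with $k\ge\ell$, such that the local character expansion holds on $C_c(\g/\varpi^{-k}\Lambda)$. By linear independence and \eqref{eq:hom}, the number $q^{kd(\OO)}c_\OO(\pi)$ is a fixed linear combination of the values of $D_\pi$ on $\varpi^{-k}(X_i+\Lambda)$, for finitely many fixed $X_i$. Each value lies between $0$ and $\dim\pi^{K_{k+O(1)}}\ll q^{\ell\delta(\pi)}$. This proves the first bound. The second follows from the first if $n\ge k$, and from Theorem \ref{thm:volume} otherwise.
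\end{proof}

\subsection{The conjecture of Dalal, Gerbelli-Gauthier, and Marshall}

Say that $\bG$ is \emph{of linear type} if its adjoint group $\bG_{\mathrm{ad}}$ is a product, possibly empty, of groups $\Res_{E/F}\PGL_m$ with $E/F$ finite. Write $G_{\mathrm{ad}}=\bG_{\mathrm{ad}}(F)$. What distinguishes these groups is that their orbits lose no dimension when they degenerate to the nilpotent cone.

\begin{lem}\label{lem:linear}
If $\bG$ is of linear type, then there are $r,c>0$ such that $\mu_\OO(\Lambda)\ge c$ for every orbit $\OO$ in $\g(r)$.
\end{lem}

\begin{proof}
Let $(\OO_k)$ be a sequence of orbits with $\rho(\OO_k)\to0$. It suffices to bound $\mu_{\OO_k}(\Lambda)$ away from $0$ along a subsequence.

The algebra $\g$ is the sum of its centre and of algebras $\mf{sl}_m(E)$. Choose $X_k\in G_{\mathrm{ad}}\cdot\OO_k$ whose simple components are in rational canonical form. We may assume that the degrees of the invariant factors do not depend on $k$. Their non-leading coefficients tend to $0$, as do the central components. So $X_k$ tends to a nilpotent element $e$ whose Jordan blocks have those degrees as their sizes. The dimension of the centraliser of a matrix depends only on the degrees of its invariant factors, so $\dim\OO_k=\dim G\cdot e$.

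The image of $G$ has finite index in $G_{\mathrm{ad}}$. After passing to a subsequence and conjugating by a fixed element, we may assume that $X_k\in\OO_k$. After a further conjugation by an element of $G$, we may assume that $e\in\Lambda$.

Let $B$ be a small ball about $0$ in a complement to the centraliser of $e$ in $\g$. For all $X$ near $e$, the map $W\mapsto\exp(W)\cdot X$ is an injective immersion of $B$ in $\Lambda\cap G\cdot X$. The pull-back of the symplectic form depends continuously on $(W,X)$, and is non-degenerate at $(0,e)$. For $X=X_k$, the image is open in $\OO_k$ by the equality of dimensions. Its Liouville measure is therefore bounded away from $0$ for large $k$.
\end{proof}

If $\bG$ is quasi-split, then choose a regular $\mf{sl}_2$-triple $(e,h,e^-)$ in $\g$. The Kostant slice $e+\ker(\ad e^-)$ is transverse to the orbits that it meets, and meets each regular geometric orbit exactly once \cite{Kos}. Let $\mc K$ be the union of its $G_{\mathrm{ad}}$-conjugates. This set is open, and is stable under multiplication by squares. It contains all regular nilpotent elements of $\g$, since they form a single $G_{\mathrm{ad}}$-orbit. If $\bG$ is not quasi-split, then $\g$ has no regular nilpotent elements, and we let $\mc K$ be empty.

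\begin{lem}\label{lem:nonlinear}
If $\bG$ is not of linear type, then some regular, semisimple element of $\g$ has a neighbourhood disjoint from $\mc K$.
\end{lem}

\begin{proof}
We may assume that $\bG$ is quasi-split. We first find two regular, semisimple elements that are conjugate over $\overline F$, but not under $G_{\mathrm{ad}}$.

A connected Dynkin diagram with Galois action, other than one of type $\mathsf A$ with trivial action, has a stable subdiagram of one of the types in the table below. Thus $\bG_{\mathrm{ad}}$ has a standard Levi subgroup $\mathbf M$ whose adjoint group is $\Res_{E/F}\mathbf H$, with $\mathbf H$ quasi-split over $E$ of one of these types.
\[
\begin{array}{c|cccccc}
\mathbf H&\mathsf C_2&\mathsf G_2&{}^1\mathsf D_4&{}^2\mathsf A_2&{}^2\mathsf A_3&{}^3\mathsf D_4,\ {}^6\mathsf D_4\\\hline
|H^1(E,\mathbf T)|&4&4&16&4&8&4\\
|H^1(E,\mathbf H)|&2&1&4&1&2&1
\end{array}
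\]
We now specify the maximal torus $\mathbf T$ of $\mathbf H$. Every action of the Galois group on the root system that lifts its action $\theta$ on the diagram comes from a maximal torus \cite{Gil,Rag}. In the first five cases, let the Galois group act by $\pm1$ through a non-trivial quadratic character, which for ${}^2\mathsf A_2$ and ${}^2\mathsf A_3$ is the character of the splitting field. In the last case, use $\chi\theta$, where $\chi$ is a quadratic character that is non-trivial on the kernel of $\theta$.

By \cite[Theorem 1.2]{Kot86}, the map $H^1(E,\mathbf T)\to H^1(E,\mathbf H)$ is the homomorphism on Galois coinvariants induced by the projection from the coweight lattice to its quotient by the coroot lattice. This gives the orders in the table, so the kernel is non-trivial. Hence $[\m,\m]$ contains two regular, semisimple elements that are conjugate under $\mathbf M(\overline F)$, but not under $\mathbf M(F)$. Add to both the same central element of $\m$, chosen so that they become regular in $\g$. Every element of $\bG_{\mathrm{ad}}(\overline F)$ carrying one to the other then lies in $\mathbf M(\overline F)$, so they are not $G_{\mathrm{ad}}$-conjugate.

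Let $X$ be the point of the Kostant slice in their geometric orbit. At least one of the two, say $X'=g\cdot X$ with $g\in\bG_{\mathrm{ad}}(\overline F)$, is not $G_{\mathrm{ad}}$-conjugate to $X$. The cocycle $\sigma\mapsto g^{-1}\sigma(g)$ has non-trivial class in the centraliser of $X$ in $\bG_{\mathrm{ad}}$. Let $\ft$ be the centraliser of $X$ in $\g$. For every regular $Y\in\ft$, the element $g\cdot Y$ is then rational, and is not $G_{\mathrm{ad}}$-conjugate to $Y$. If $Y$ is near $X$, then $Y\in\mc K$, and so $g\cdot Y\notin\mc K$. The $G$-conjugates of these elements $g\cdot Y$ fill out a neighbourhood of $X'$.
\end{proof}

\begin{thm}\label{thm:main}
The estimate \eqref{eq:conj} holds for all $\epsilon>0$, uniformly in $\pi$ and $n$, if and only if $\bG$ is of linear type. More precisely, we have the following.
\begin{enumerate}
\item If $\bG$ is of linear type, then there is $C$ such that every irreducible $\pi$ satisfies
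\begin{align*}
\dim\pi^{K_n}&\le C\,q^{n\dGK(\pi)}&&\text{for all }n\ge0,\\
\dim\pi^{K_n}&\ge C^{-1}q^{n\dGK(\pi)}&&\text{for all }n\ge\ell(\pi)+C,\\
|c_\OO(\pi)|&\le C\,q^{\ell(\pi)(\dGK(\pi)-d(\OO))}&&\text{for all nilpotent }\OO.
\end{align*}
\item If $\bG$ is not of linear type, then there are $c>0$ and irreducible, tempered representations $\pi_j$ such that, for all large $j$,
\[
\dim\pi_j^{K_{2j}}\ge c\,q^{2j(\dGK(\pi_j)+1)}.
\]
\end{enumerate}
\end{thm}

\begin{note}
For $\GL_m$, the first and third bounds in (1) are \cite[Theorem 1.2.1 and Corollary 1.2.2]{DGM} with $\epsilon$ removed.
\end{note}

\begin{proof}
Suppose that $\bG$ is of linear type, and take $r$ from Lemma \ref{lem:linear}. By \eqref{eq:level}, there is $C\ge n_0$ such that $\varpi^n\OO\subset\g(r)$ whenever $n\ge\ell(\pi)+C$ and $\OO\in\WW(\pi)$. For these $n$, Theorem \ref{thm:volume} and Lemma \ref{lem:linear} give
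\[
\dim\pi^{K_n}\asymp\sum_{\OO\in\WW(\pi)}q^{nd(\OO)}\mu_{\varpi^n\OO}(\Lambda)\asymp q^{n\delta(\pi)}.
\]
Letting $n\to\infty$ shows that $\delta(\pi)=\dGK(\pi)$. This proves the lower bound in (1). The upper bounds now follow from Theorem \ref{thm:volume} and Corollary \ref{cor:coeff}.

Suppose that $\bG$ is not of linear type, and let $\Gamma$ be an element as in Lemma \ref{lem:nonlinear}. After multiplying it by a square, we may assume that $\Gamma\in\Lambda$. Put $\Gamma_j=\varpi^{-2j}\Gamma$. By the Plancherel theorem, some irreducible, tempered $\pi_j$ contains $\tau_{\Gamma_j}$. The $K'$-orbit of $\Gamma_j+\Lambda$ lies in $\varpi^{-2j}\Lambda$, so Theorem \ref{thm:Kirillov} shows that $\tau_{\Gamma_j}$ is trivial on $K_{2j}$. Since $\ad\Gamma$ has $2d_G$ non-zero eigenvalues, Lemma \ref{lem:types}(3) gives
\[
\dim\pi_j^{K_{2j}}\ge\dim\tau_{\Gamma_j}\gg q^{2jd_G}.
\]

It remains to show that $\dGK(\pi_j)\le d_G-1$ for large $j$. Suppose that $c_\OO(\pi_j)\ne0$ for a regular nilpotent orbit $\OO$. Choose a compact, open subset $B$ of $\mc K$ that meets $\OO$. By Lemma \ref{lem:leading}, we have $D_{\pi_j}(\varpi^{-2n}B)>0$ for large $n$. Hence $D_{\pi_j}$ is non-zero on some coset of $\Lambda$ contained in $\mc K$. By Lemma \ref{lem:types}(2), the coset $\Gamma_j+\Lambda$ meets $\mc K$, and therefore so does $\Gamma+\varpi^{2j}\Lambda$. By the choice of $\Gamma$, this is impossible for large $j$.
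\end{proof}

\end{document}
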